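# A nearly exponential lower bound for Borsuk's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(d)$ be the least number of parts of smaller diameter into which every bounded set of positive diameter in $\mathbb R^d$ can be divided. We prove that $f(d)\ge 2^{d/(\log d)^{O(1)}}$, improving the lower bounds of the form $c^{\sqrt d}$ that go back to Kahn and Kalai. Together with the known exponential upper bound, this gives $\log f(d)=d^{1-o(1)}$. The examples are binary linear codes.

## 1. Introduction

Borsuk [5] asked whether $f(d)=d+1$. Kahn and Kalai [10] showed that $f(d)\ge 1.2^{\sqrt d}$ for large $d$, and Raigorodskii [14] raised the base to $1.2255\ldots$. Akhiiarov, Koshelev, Kupavskii and Raigorodskii [1] recently raised it again, proving in particular that $\limsup f(d)^{1/\sqrt d}\ge1.3839$. Bounds of the same shape are known in $\ell_p^d$ [15].

In the other direction, Schramm [17] and Bourgain and Lindenstrauss [6] proved that $f(d)\le(\sqrt{3/2}+o(1))^d$. The bibliography of [4] also lists two informal notes announcing improvements for Borsuk's problem, which I have not seen. Every lower bound known to me has the form $c^{\sqrt d}$, leaving the growth exponent of $\log f(d)$ between $1/2$ and $1$. We show that it is $1$.

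**Theorem 1.** There is an absolute constant $c$ with the following property. For every sufficiently large $d$ there is a nonzero binary linear code $\mathcal C\subseteq\{0,1\}^d$ in which every subset of smaller diameter than $\mathcal C$ has at most $2^{-d/(\log d)^c}|\mathcal C|$ points. Consequently
$$f(d)\ge 2^{d/(\log d)^c}\qquad\text{and}\qquad \lim_{d\to\infty}\frac{\log\log f(d)}{\log d}=1.$$

On $\{0,1\}^d$ the $\ell_p$ distance is an increasing function of the Hamming distance. So the same lower bound holds in $\ell_p^d$ for every $1\le p<\infty$. Kalai [11, §2] proposed binary linear codes as a route to exponential lower bounds. We do not remove the logarithmic factor, so we do not decide whether $f(d)\ge(1+\varepsilon)^d$ for some fixed $\varepsilon>0$.

### The method

Edel, Rains and Sloane [7] build kissing configurations by treating the support of a vector separately from its values, and by using a code of large relative distance at every length in a geometric sequence. Our construction loosely resembles theirs in both respects. Our distance between $x$ and $y$ depends only on the support of $z=x-y$. The values are constrained by a code that has large relative distance on every block of length $1,2,4,\dots$.

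The distance is a decreasing function of an energy
$$E(z)=\#\{\text{keys on which $z$ vanishes}\}+\text{penalties}-\text{rewards}.$$
Each key, penalty and reward involves at most eight symbols of $z$, and there are only nearly linearly many of them. This keeps the dimension nearly linear.

The zero pattern of $z$ is read as the contents of a memory. A reward is earned by storing a certificate that $z$ vanishes on a key. False or duplicate certificates incur penalties, so $E\ge0$ (Section 5). Thus pairs with $E(x-y)=0$ are diameters.

If an adversary forces symbols of $z$ to vanish, we can restore $E=0$ by writing more certificates (Section 6). He may destroy all the memory that can observe a given block. We then make the block of twice the size vanish and observe that instead, which is where the multiscale code is needed. A density increment argument converts this repair strategy into Theorem 1.

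The proof borrows the ideas of write-once memory [16], pruning a damaged expander [19], and restricting a dense family until it is spread [9, 12].

## 2. Parameters and tools

Let $m$ be a large integer, $n=2^m$ and $V=\mathbb F_2^m$. For $0\le h\le m$, a *block of level $h$* is a coset of the span of the first $h$ basis vectors. Any two blocks are nested or disjoint.

Put $\delta=m^{-3}$ and $\eta=\delta/8$. Let $D_0$ be the least power of $4$ with $D_0\ge16m^2/\eta^2$. Let $Q=2^q$ be the least power of $2$ with $Q\ge m^2$, and put $\Lambda=Q^8$. Let $M$ be the least power of $4$ with $M\ge m^\gamma$, and put
$$D=M^2,\quad C=M^{10},\quad K=M^{40},\quad W=4KCM^3,\quad \omega=C/\eta,\quad k=n/(KC).$$

We write $\operatorname{poly}(m)$ for a quantity bounded by a fixed power of $m$ **whose exponent does not depend on $\gamma$**. Only finitely many such bounds occur. We choose the constant $\gamma$ so that $M$ exceeds twice each of them. We then take $m$ large, so that in particular $W\le n$. A polynomial-time computation on $O(m)$ bits, with the parameters among its inputs, has a circuit of size $\operatorname{poly}(m)$.

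### Expanders

We use the small-bias construction of [2]. For $L=4^s\le n$, identify $i\in[L]$ with $(\alpha,\beta)\in\mathbb F_{2^s}^2$ and put
$$g_L(i)=(\operatorname{Tr}(\alpha^t\beta))_{0\le t<m}\in V.$$
This is computable in polynomial time. The mean of a nontrivial character of $V$ over the $g_L(i)$ is the fraction of $\alpha$ that are roots of a certain nonzero polynomial of degree less than $m$. It therefore lies in $[0,m/\sqrt L]$.

Let $G_L$ be the graph on $V$ in which $u$ has neighbours $u+g_L(i)$, counted with multiplicity. Keeping only the first $h$ coordinates of each $g_L(i)$ gives a graph $G_{L,h}$ on each block of level $h$. In either graph, with vertex set $U$, the expander mixing lemma gives
$$e(A,B)\le \frac{L|A||B|}{|U|}+m\sqrt{L|A||B|}.\tag{1}$$
Here $e(A,B)$ counts the pairs $(u,i)$ with $u\in A$ whose $i$th neighbour is in $B$.

For $F\subseteq U$, let $\operatorname{core}(F)$ be the largest set $Z\subseteq U\setminus F$ in which every vertex has at least $(1-\eta)L$ neighbours in $Z$. It shrinks as $F$ grows.

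**Lemma 2.** Suppose $L\ge D_0$.

(a) If $|F|\le|U|/2$, then at most $4m^2|F|/L$ vertices have all their neighbours in $F$.

(b) $|U\setminus\operatorname{core}(F)|\le4|F|/\eta$.

(c) Any two vertices of $\operatorname{core}(F)$ are joined within it by a path with at most $2m+1$ vertices.

*Proof.* (a) If $Y$ is the set of such vertices, (1) gives $L|Y|\le L|Y|/2+m\sqrt{L|Y||F|}$.

(b) We may assume $0<|F|\le\eta|U|/4$. Obtain the core from $U\setminus F$ by deleting offending vertices one at a time. If at least $|F|$ are deleted, let $Y$ consist of the first $|F|$. Then
$$\eta L|F|\le e(Y,F\cup Y)\le \eta L|F|/2+m\sqrt{2L}\,|F|<\eta L|F|,$$
a contradiction.

(c) Let $A$ be a nonempty subset of the core, and let $B$ be its neighbourhood in the core. Then $e(A,B)\ge3L|A|/4$. If $|B|\le|U|/2$, (1) gives $|B|\ge L|A|/(16m^2)\ge2|A|$. So every ball of radius $m$ in the core has more than $|U|/2$ vertices, and any two such balls meet. ∎

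### Two cited results

The first is the disperser of Ta-Shma, Umans and Zuckerman [18]. The form below follows from the graph called $F_{m-1}$ in [20, §2].

**Lemma 3.** There are $\Delta=\operatorname{poly}(m)$ and a polynomial-time computable map $\Gamma:\{0,1\}^{4m}\times[\Delta]\to V$ with the following property. If $F\subseteq V$ and $|F|<n/2$, then fewer than $n$ strings $w$ satisfy $\Gamma(w,i)\in F$ for all $i$.

The second is the spread lemma [3, 8], in the form of [13]. Let $A$ be a random set of size at most $s$, where $s\ge2$, with $\Pr(T\subseteq A)\le R^{-|T|}$ for every $T$. If $p\ge c_0(\log s)/R$, for an absolute constant $c_0$, then a $p$-random subset of the ground set contains a possible value of $A$ with probability at least $0.9$.

Write $\Sigma=\mathbb F_2^q$.

**Lemma 4.** Let $x$ be a random word in $\Sigma^J$, where $|J|\le n^3$. Suppose that $\Pr(x_T=v)\le(2/Q)^{|T|}$ for all $T\subseteq J$ and all $v$. Then two possible values of $x$ differ in every coordinate.

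*Proof.* Regard $x$ as the subset $\{(j,x_j):j\in J\}$ of $J\times\Sigma$. Since $Q\ge m^2$, the spread lemma applies with $p=1/2$. With positive probability, both the random subset and its complement contain a possible value of $x$. ∎

## 3. A code with large distance at every scale

Call $I\subseteq V$ *closed* if every block $B\not\subseteq I$ has at least $|B|/(4m)$ points outside $I$. A *cell* is a coordinate with values in $\Sigma$.

**Lemma 5.** Let $w\ge1$. Give each point of $V$ exactly $w$ *work cells* and $8m^2w$ *pad cells*. There is an $\mathbb F_2$-linear code on these cells such that:

(a) A codeword that is nonzero on a block is nonzero in at least a $\delta$ fraction of the cells of that block.

(b) If $I$ is closed, every assignment to the work cells outside $I$ extends to a codeword that vanishes on all cells of $I$.

*Proof.* Put $\beta=qw\ge4$. For each block $B$, in increasing order of level, we choose a linear map $H_B$ from the bits of $B$ to $\mathbb F_2^{\beta|B|}$. The code is the common kernel of these maps.

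For $P\subseteq B$, let $U_P$ be the space of words supported on the pad cells of $P$ that satisfy the checks of all proper subblocks of $B$. We require two properties:

1. $\ker H_B$ contains no nonzero word of relative bit weight less than $\delta$.
2. $H_B$ is surjective on $U_P$ whenever $|P|\ge|B|/(4m)$.

Choose $H_B$ uniformly at random. With $H_2$ the binary entropy function, $(8m^2+1)H_2(\delta)\le1/2$ for large $m$. So there are at most $2^{\beta|B|/2}$ words of low weight, and property 1 fails with probability at most $2^{-\beta|B|/2}\le1/4$.

For $P$ as in property 2,
$$\dim U_P\ge 2m\beta|B|-m\beta|B|\ge3\beta|B|.$$
A union bound over $P$ and over nonzero functionals on the target shows that property 2 fails with probability at most $2^{|B|}2^{\beta|B|}2^{-3\beta|B|}\le1/4$. So a suitable $H_B$ exists.

Property 1 gives (a), since the fraction of nonzero cells is at least the fraction of nonzero bits.

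For (b), construct the word on each block $B$ by induction on its level. If $B\subseteq I$, use zero. Otherwise start with the words already constructed on the two halves of $B$, or at level $0$ with the prescribed work cells and zero pads. Then add an element of $U_{B\setminus I}$ to satisfy the check $H_B$. ∎

## 4. The construction

Take two copies of $V$, whose elements are called *hosts* and *workers*. Both are called *sites*, and each block lies within one copy. Every site has a distinguished work cell, its *life cell*. A host has no other work cell. All workers have the same further work cells, specified below.

Add pad cells as in Lemma 5. Let $X$ be the direct product of the resulting code on the hosts and the resulting code on the workers.

Given $z\in X$, a cell is *marked* if $z$ is zero there. A site is *live* if its life cell is unmarked, and *null* if all its cells are marked.

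### 4.1 Keys

A worker $u$ has the following list of *partners*, in which repetitions are kept as separate entries.

- The $K$ host entries are the hosts $u+g_K(i)$.
- The worker entries are $u$ itself, its $D$ neighbours in $G_D$, and its $D_0$ neighbours in each $G_{D_0,h}$. There are at most $2M^2$ of these.

Divide $[W]$ into consecutive intervals, allotting $CM$ indices to each host entry and $KCM$ indices to each worker entry. Allot the remaining indices to $u$.

A *key* is a pair $\kappa=(u,i)$ with $u$ a worker and $i\in[W]$. It determines a sequence of sites $x_1(\kappa),x_2(\kappa),\dots$ as follows.

- $x_1(\kappa)$ is $u$.
- $x_2(\kappa)$ is the partner to which $i$ is allotted.
- $x_3(\kappa)$ is the host $u+g_W(i)$.
- For $s\in[n^2]$ and $t\in[\Delta]$, the site $x_{3+(s-1)\Delta+t}(\kappa)$ is the worker $\Gamma((\kappa,s),t)$, with $(\kappa,s)$ encoded in $4m$ bits.

The map $(\kappa,j)\mapsto x_j(\kappa)$ has a circuit of size $\operatorname{poly}(m)$. It depends only on the parameters, and not on anything defined below.

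### 4.2 Memory

A *switch* is a pair of work cells of a worker, called its set cell and its cancel cell. It is *on* if the worker is live, the set cell is marked, and the cancel cell is unmarked.

**Flags.** For each level $h$, a worker $u$ has one switch for each host $u+g_K(i)$, $i\in[K]$, and one for each worker $u+g_D(i)$, $i\in[D]$. These switches are *flags*. A flag *watches* the corresponding site, and *its block* is the level-$h$ block containing that site. Informally, a flag that is on asserts that every site of its block is null.

A flag is named by $h$, $i$ and the type of the watched site. The flags with the same name whose owners lie in one level-$h$ block form a *team*. They have a common block and watch its sites bijectively. Through its owners, a team carries the graph $G_{D_0,h}$.

**Registers.** A *register* is a switch together with $O(m)$ further work cells. If the switch is on, the register *holds* the *record* encoded in binary by the marks of those cells. Each worker has $C$ registers for each of three kinds of record:

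- *anchors* $(\kappa,j,x,\sigma)$, where $x$ is a site and $\sigma$ is the name of a flag;
- *wires* $(\kappa,j,t)$, where $1\le t\le2m+1$;
- *claims* $(\kappa,j)$.

Here $\kappa$ is a key, and $j$ is a position in its sequence, called the *index* of the record. Every record has a unique encoding, and other strings are malformed records.

### 4.3 Rules

Each worker $u$ has the following weighted rules.

**R1** (one rule, of weight $3C$). All records held at $u$ are well formed and satisfy the conditions below, where "neighbour" refers to $G_D$.

- An anchor $(\kappa,j,x,\sigma)$ has $x=x_j(\kappa)$.
- A claim $(\kappa,j)$ has $j\ge4$ and $x_j(\kappa)=u$. No two registers at $u$ hold the same claim.
- For an anchor or claim with key $\kappa$ and index $j>1$, some neighbour holds a wire $(\kappa,j-1,\cdot)$.
- For a wire $(\kappa,j,t)$, some neighbour holds the wire $(\kappa,j,t-1)$ if $t>1$, or an anchor $(\kappa,j,\cdot,\cdot)$ if $t=1$.

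**R2** (one rule of weight $1$ for each anchor register and each flag $\sigma$ of $u$). If the register holds $(\cdot,\cdot,x,\sigma)$, then $\sigma$ is on and $x$ lies in its block.

**R3** (one rule of weight $\omega$ for each flag of $u$). If the flag is on, then at least $(1-\eta)D_0$ of its neighbours in its team are on.

### 4.4 Tests

A *test* is a function $X\to\{-1,0,1\}$ with an owner $u$, which is a worker, and one entry from the partner list of $u$. It depends only on the marks of at most six cells of these two sites, one being the life cell of $u$. It is zero unless $u$ is live. We use three kinds of test.

**Rule tests.** A rule of $u$ is a Boolean function of the marks of some number $r$ of life cells, flag cells and register cells. Fix a circuit of fan-in two for it, with $s$ nodes including the inputs.

Give $u$ further work cells: $r+1$ *pages*, each with one cell per node, and $r$ *turn cells*. Page $p$ is *current* if turn cell $p-1$ is marked and turn cell $p$ is unmarked, where a condition on a nonexistent turn cell is omitted. At least one page is always current.

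For each page and each node, include a test that equals $1$ if $u$ is live, the page is current, and the mark of the node's cell is wrong. For an input node, "wrong" means that it differs from the actual input. For a gate, it means that it disagrees with the gate applied to the marks of its predecessors on that page. Include also a test that equals $1$ if $u$ is live, the page is current, and its output is false. These tests equal $0$ otherwise.

Repeat all these tests as many times as the weight of the rule. If a rule fails at a live worker, its tests then sum to at least its weight.

**Reading tests.** Suppose a flag watches a site with $s$ cells, pads included. For each of these cells, include $\lceil\omega/s\rceil$ copies of the test that equals $1$ if the flag is on and the cell is unmarked, and $0$ otherwise.

**Rewards.** For each claim register, include the test that equals $-1$ if its switch is on, and $0$ otherwise.

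We now count. Rule R1 has at most $\operatorname{poly}(m)DC$ inputs. By comparing all pairs of registers, it has a circuit of size $\operatorname{poly}(m)DC^2$. It therefore needs at most $\operatorname{poly}(m)D^2C^4\le KC$ cells and tests. Each instance of R2 or R3 has a circuit of size $\operatorname{poly}(m)$. Hence a worker has at most $\operatorname{poly}(m)KC$ cells, and owns at most $\operatorname{poly}(m)KC$ rule tests and rewards. All of these use worker entries.

A flag has at most $s+\omega$ reading tests, and $s=8m^2+1$ when it watches a host. So for each owner there are at most $\operatorname{poly}(m)C$ tests per host entry, and at most $\operatorname{poly}(m)KC$ tests per worker entry.

Since $\Lambda=\operatorname{poly}(m)$, the choice of $M$ lets us **assign each test to exactly $\Lambda$ keys with the same owner and entry, so that each key receives at most one test**. Fix such an assignment.

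### 4.5 The energy and the point set

Let $T_\kappa$ consist of the life cells of $x_1(\kappa),x_2(\kappa),x_3(\kappa)$, together with the cells of the test assigned to $\kappa$, if there is one. Then $|T_\kappa|\le8$, and $T_\kappa$ lies within these three sites. Define
$$E(z)=\#\{\kappa: z\text{ vanishes on }T_\kappa\}+\sum_{\text{tests }\tau}\tau(z).$$

**Lemma 6.** Put $d_m=nW\Lambda^2$. There is a linear map $\Psi:X\to\mathbb F_2^{d_m}$ such that $\Psi(z)$ has Hamming weight $(d_m-\Lambda^2E(z))/2$.

*Proof.* Let $\varphi_\kappa$ be the function on $\Sigma^{T_\kappa}$ that equals $\Lambda$ at $0$. Elsewhere let it equal the test assigned to $\kappa$, or $0$ if there is none. Every test vanishes at $0$, so $\sum_\kappa\varphi_\kappa=\Lambda E$.

The group $\Sigma^{T_\kappa}$ has order $g$ dividing $\Lambda$. Each Fourier coefficient of $\varphi_\kappa$ is an integer multiple of $1/g$, and is at least $(\Lambda-(g-1))/g>0$. The coefficients sum to $\varphi_\kappa(0)=\Lambda$. Hence $\Lambda\varphi_\kappa$ is a sum of exactly $\Lambda^2$ characters, with repetitions.

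Summing over the $nW$ keys gives $\Lambda^2E(z)=\sum_{i=1}^{d_m}(-1)^{\psi_i(z)}$ for some linear forms $\psi_i$. Take $\Psi=(\psi_i)$. ∎

## 5. The energy is nonnegative

**Proposition 7.** $E(z)\ge0$ for every $z\in X$.

*Proof.* Call a flag *false* if it is on and its block contains a site that is not null.

*Step 1. The reading tests and the tests of R3 sum to at least $C$ times the number of false flags.*

Consider a team whose block $B$ is not entirely null, and let $O$ be the set of its flags that are on.

Suppose $|O|\ge(1-\delta/2)|B|$. By Lemma 5(a), at least a $\delta/2$ fraction of the cells of $B$ are unmarked and lie in sites watched by $O$. The reading tests of the team then sum to at least $\omega\delta|B|/2\ge C|O|$.

Otherwise (1) gives
$$e(O,O)\le(1-\delta/2+m/\sqrt{D_0})D_0|O|\le(1-2\eta)D_0|O|.$$
A member of $O$ that satisfies R3 contributes at least $(1-\eta)D_0$ to $e(O,O)$. So at least $\eta|O|$ members violate R3, and their tests sum to at least $\omega\eta|O|=C|O|$. Summing over teams proves Step 1.

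*Step 2. Faulty records.*

Count records separately for each register that holds one. Call a record *faulty* if its worker violates R1, or if it is an anchor that violates R2 or names a false flag.

A worker holds at most $3C$ records, and a flag is named by at most $C$ anchors. So, by the weights of R1 and R2 and by Step 1, the number of faulty records is at most the sum of all rule tests and reading tests. It remains to prove that
$$\#\{\text{claims}\}\le\#\{\text{faulty records}\}+\#\{\kappa:z\text{ vanishes on }T_\kappa\}.\tag{2}$$
Note that if an anchor with key $\kappa$ and index $j$ is not faulty, then $x_j(\kappa)$ is null.

*Step 3. Proof of (2).*

Charge each faulty claim to itself. Now fix a key $\kappa$. By R1, its nonfaulty claims have distinct indices $4\le j_1<\dots<j_r$, and each site $x_{j_i}(\kappa)$ is live.

Start at the claim of index $j_i$ and repeatedly pass to a predecessor supplied by R1. Until a faulty record is met, this passes through wires and anchors with key $\kappa$, and it visits anchors of indices $j_i-1,j_i-2,\dots,1$ in turn.

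If $i>1$, an anchor of index $j_{i-1}$ must be faulty, because $x_{j_{i-1}}(\kappa)$ is live. So we meet a faulty wire or anchor with index in $[j_{i-1},j_i)$. Charge the claim to it.

If $i=1$ and we meet a faulty wire or anchor, its index is less than $j_1$, and we charge the claim to it. If we meet none, then $x_1(\kappa),x_2(\kappa),x_3(\kappa)$ are null. So $z$ vanishes on $T_\kappa$, and we charge the claim to $\kappa$.

The index ranges are disjoint, so nothing is charged twice. This proves (2). ∎

## 6. The repair strategy

Call a set $S$ of cells *balanced* if it has the following two properties.

**(B1)** Every assignment to the work cells outside $S$ extends to a word of $X$ that vanishes on $S$.

**(B2)** If $z\in X$ vanishes on $S$ and is nonzero in every work cell outside $S$, then $E(z)=0$.

**Proposition 8.** Suppose an adversary names up to $k$ work cells $c_1,c_2,\dots$, one at a time and adaptively. There is a strategy that produces balanced sets $S_0\subseteq S_1\subseteq\cdots$, where $S_i$ depends only on $c_1,\dots,c_i$ and contains $c_i$ for $i\ge1$.

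### 6.1 The strategy

We maintain a growing set $S$, and regard its cells as the marked ones. To *kill* a site is to add all its cells to $S$, after which it is *dead*. Life cells are added in no other way, so every site is either live or dead.

A record is *written* by marking the set cell and the appropriate data cells of a *fresh* register, meaning one never written before. It is *erased* by marking the cancel cell. The records at a worker disappear when it dies.

We use the following terms.

- A worker is *frail* if, for some level $h$, it lies outside $\operatorname{core}(F)$ in the graph $G_{D_0,h}$ on its level-$h$ block, where $F$ is the set of dead workers of that block. In particular, dead workers are frail.
- A worker is *usable* if it is not frail and has a fresh anchor register.
- The *routing core* $Z$ is $\operatorname{core}(F)$ in $G_D$, where $F$ is the set of workers that are dead or have no fresh wire register.
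- A key $\kappa$ is *dead* if $x_1(\kappa),x_2(\kappa),x_3(\kappa)$ are dead. In that case $\ell(\kappa)\ge4$ denotes the least $j$ for which $x_j(\kappa)$ is live.

As $S$ grows, the sets of frail workers, unusable workers and dead keys can only grow. The routing core can only shrink, and each $\ell(\kappa)$ can only increase.

For each dead key $\kappa$ we maintain a *certificate*, made of $\ell=\ell(\kappa)$ *stations* and $\ell-1$ *links*.

- For $j<\ell$, station $j$ is an anchor $(\kappa,j,x_j(\kappa),\sigma)$ at a worker that is not frail. The block of its flag $\sigma$ is entirely dead and contains $x_j(\kappa)$.
- Station $\ell$ is the claim $(\kappa,\ell)$ at the worker $x_\ell(\kappa)$.
- Link $j$ consists of wires $(\kappa,j,1),(\kappa,j,2),\dots$ along a path in $G_D$ with at most $2m+1$ vertices. The path runs from a neighbour of the worker holding station $j$ to a neighbour of the worker holding station $j+1$.

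After every kill, we erase all anchors at frail workers. We also erase what remains of any link that has lost a wire or one of its two stations.

Initially all sites are live and all switches are off. On the first page of each rule we write the correct values of its circuit. This defines $S_0$.

If the adversary names a cell already in $S$, we do nothing. Otherwise we kill its site, and then repeatedly perform the first applicable operation in this list.

1. If a block $B$ has at least one but fewer than $|B|/(4m)$ live sites, kill them.
2. If $B$ is a maximal entirely dead block and no usable worker has a flag with block $B$, kill all sites in the block of the next level that contains $B$.
3. If a live worker has no fresh claim register, or has no neighbour in $Z$, kill it.
4. Write a missing station of a dead key. An anchor is written at a usable worker.
5. Write a missing link of a dead key, along a path in $Z$.

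When no operation applies, we finish the round with two updates.

First we arrange that a flag of level $h$ is on exactly when its block is entirely dead and its owner lies in the level-$h$ core used to define frailty. The first condition can only become true and the second can only become false. So each flag is set at most once and cancelled at most once.

Then, for each rule of a live worker whose inputs changed in this round, we mark the next turn cell and write the correct values on the next page. Each of the $r$ inputs changes at most once, so $r+1$ pages suffice.

### 6.2 The strategy never gets stuck

Let $a$ and $b$ be the numbers of dead hosts and dead workers.

**Lemma 9.** At all times,
$$a\le a^*:=\frac{M^4n}{KC}\qquad\text{and}\qquad b\le b^*:=\frac{M^2n}{C},$$
and every operation called for can be carried out.

*Proof.* The bounds hold initially. Assume they have held up to the present moment. We estimate everything done so far, and then consider the next step.

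*Dead keys.* Let $N$ be their number. A dead key $(u,i)$ has both the worker $u$ and the host $u+g_W(i)$ dead. Since $Wa^*b^*=4n^2/M$, inequality (1) gives
$$N\le \frac{4n}{M}+\frac{2mn}{\sqrt M}\le n.$$

*Lengths of certificates.* After its first three terms, the sequence of a key consists of $n^2$ groups of $\Delta$ workers. We have $b<n/2$, so by Lemma 3 fewer than $n$ groups are entirely dead, counting over all keys together. Hence each $\ell(\kappa)$ exists, and
$$\sum_{\kappa\text{ dead}}\ell(\kappa)\le(3+\Delta)N+\Delta n\le Mn.$$

*Stations.* By Lemma 2(b), at most $4(m+1)b/\eta\le M^3n/C$ workers are frail. A claim $(\kappa,j)$ is written at most once, so at most $Mn$ claims have been written. An anchor is rewritten only when its worker becomes frail, and a worker holds at most $C$ anchors. So at most $Mn+M^3n\le2M^3n$ anchors have been written.

*Links.* Charge the first link between two particular written stations to the one written later. Each station is charged at most twice. Every other link replaces one that lost a wire when a worker died, and each death destroys at most $C$ links in this way. So at most
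$$2(Mn+2M^3n)+Cb\le5M^3n$$
links have been written, each with at most $2m+1$ wires.

*Unavailable workers.* Using up the registers of one kind at a worker takes $C$ writes. The preceding estimates and Lemma 2(b) therefore give
$$\#\{\text{unusable workers}\}\le \frac{3M^3n}{C},\qquad |V\setminus Z|\le\operatorname{poly}(m)\frac{M^3n}{C}.\tag{3}$$
Both numbers are less than $n/2$.

*The next operation can be carried out.* In operation 2, the block $B$ is not a whole copy of $V$, because $a,b<n$. In operation 4, a claim can be written because operation 3 does not apply. An anchor can be written because operation 2 does not apply to the maximal dead block containing $x_j(\kappa)$. In operation 5, the workers holding both stations have neighbours in $Z$, and Lemma 2(c) supplies a path. Its vertices are live and have fresh wire registers.

*The bounds survive the next step.* We count all kills, including those of the next step. The adversary causes at most $k=n/(KC)$ directly.

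If a block triggers operation 2, then every worker that watches one of its sites is unusable, and remains so. By Lemma 2(a) and (3), the union of all triggering blocks of one type has at most $12m^2M^3n/(CL)$ sites. Here $L=K$ for hosts and $L=D=M^2$ for workers. Replacing each block by the block of the next level at most doubles the size of the union, as one sees by considering the maximal triggering blocks.

Operation 3 kills at most $Mn/C$ workers for lack of claim registers. By Lemma 2(a) and (3), it kills at most $\operatorname{poly}(m)Mn/C$ for lack of a neighbour in $Z$.

So, apart from operation 1, the numbers of hosts and workers killed are at most
$$\operatorname{poly}(m)\frac{M^3n}{KC}\le\frac{a^*}2\qquad\text{and}\qquad\operatorname{poly}(m)\frac{Mn}{C}\le\frac{b^*}2 .$$

Finally, the blocks of a given level to which operation 1 has been applied are disjoint and entirely dead. In each of them it killed less than a $1/(4m)$ fraction of the sites. Only levels $1,\dots,m$ occur, so operation 1 accounts for at most a quarter of the dead sites of each type. After the next step we therefore have $a\le a^*/2+a/4$ and $b\le b^*/2+b/4$. This completes the induction. ∎

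Every operation kills a site or uses a fresh register, so each round terminates.

### 6.3 The resulting sets are balanced

Consider $S_0$, or the set $S$ at the end of a round. It consists of all cells of the dead sites and some work cells of live sites. Operation 1 does not apply, so the dead hosts and the dead workers form closed sets. Lemma 5(b) now gives (B1).

Let $z$ be as in (B2). Its marked work cells are exactly the work cells in $S$, and every dead site is null.

The records held are exactly those of the complete certificates, so R1 holds at every live worker. Each anchor is at a worker that is not frail, and names a flag whose block is dead and contains the named site. That flag is on, so R2 holds. In each team, the flags that are on form either the empty set or a core, so R3 holds.

Each rule of a live worker has exactly one current page, and that page is correct. Hence all rule tests vanish. All reading tests vanish too, because a flag that is on watches a dead site.

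The set $T_\kappa$ lies in the first three sites of $\kappa$ and contains their life cells. So $z$ vanishes on $T_\kappa$ exactly when $\kappa$ is dead. There is exactly one claim for each dead key, and there are no other claims. Thus $E(z)=0$. This proves (B2) and Proposition 8. ∎

## 7. Proof of Theorem 1

**Proposition 10.** Every $A\subseteq X$ with $|A|\ge2^{-k}|X|$ contains $x,y$ with $E(x-y)=0$.

*Proof.* For a set $S$ of cells, an *$S$-fibre* is a nonempty set of the form $\{x\in X:x_S=v\}$. If $S\subseteq S'$, then by averaging every $S$-fibre contains an $S'$-fibre in which the relative density of $A$ is at least as large.

We play the adversary in Proposition 8. We maintain a balanced set $S$ and an $S$-fibre $Y$. We start with $S_0$ and a fibre in which $A$ has relative density at least $2^{-k}$.

Let $J$ be the set of work cells outside $S$, so that $|J|\le n^3$. Let $x$ be uniform in $A\cap Y$. If $x_J$ satisfies the hypothesis of Lemma 4, then two words of $A\cap Y$ differ in every cell of $J$. They agree on $S$, so by (B2) their difference has energy zero, and we are done.

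Otherwise there are a nonempty $T\subseteq J$ and a value $v$ with $\Pr(x_T=v)>(2/Q)^{|T|}$. By (B1) and linearity, the same event has probability exactly $Q^{-|T|}$ for a uniform word of $Y$. So restricting to $x_T=v$ multiplies the relative density of $A$ by more than $2^{|T|}$.

A relative density cannot exceed $1$. Hence all the sets $T$ chosen so far, including this one, have total size at most $k$. We may therefore name the cells of $T$ one at a time, and obtain a balanced set $S'\supseteq S\cup T$. Inside the restricted fibre, choose an $S'$-fibre without decreasing the density, and repeat.

There can be at most $k$ such restrictions, so the first case eventually occurs. ∎

Let $\mathcal C=\Psi(X)\subseteq\mathbb F_2^{d_m}$. By Lemma 6, the Hamming distance between $\Psi(x)$ and $\Psi(y)$ is
$$\tfrac12\bigl(d_m-\Lambda^2E(x-y)\bigr).$$
By Proposition 7 this is at most $d_m/2$. A subset of $\mathcal C$ of density at least $2^{-k}$ has a preimage of the same density in $X$. By Proposition 10, it contains two points at distance exactly $d_m/2$.

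So $\mathcal C$ has diameter $d_m/2$, and every subset of smaller diameter has fewer than $2^{-k}|\mathcal C|$ points.

Since $\gamma$ is an absolute constant, there is an absolute constant $c_1$ with
$$2^m\le d_m\le2^mm^{c_1}\qquad\text{and}\qquad k\ge2^m/m^{c_1}.$$
Given a large $d$, take the largest $m$ with $d_m\le d$, and append zero coordinates to $\mathcal C$. Then $m\le\log_2d$ and $d<2^{m+1}(m+1)^{c_1}$. It follows that $k\ge d/(\log d)^c$ for an absolute constant $c$.

This proves the assertion about codes, and with it the lower bound on $f(d)$. The limit follows from the exponential upper bound of [6, 17]. ∎
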